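\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{obs}{Observation}
\newtheorem{qst}{Question}
\newtheorem{defi}{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\Can}{\mathfrak{C}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}

\title{Coarse non-embeddability of the Brin--Thompson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Brin--Thompson group $2V$ has no coarse embedding into Hilbert space, nor into $L_p$ for any $1\le p<\infty$. Hence $nV$ embeds coarsely into Hilbert space if and only if $n=1$, and for every $n\geq 2$ the group $nV$ is not exact. To our knowledge, these are the first classical groups, as opposed to groups constructed for the purpose, that are shown not to embed coarsely into Hilbert space. The proof uses no small cancellation theory.
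\end{abstract}

\maketitle

\section{\textbf{Introduction}}

A map $f$ from a countable group $\Gamma$ to a Banach space is a \textbf{coarse embedding} if
$$\sup_{x\in\Gamma}\|f(gx)-f(x)\|<\infty\ \text{ for each } g\in \Gamma,\qquad\text{and}\qquad \inf_{x\in\Gamma}\|f(gx)-f(x)\|\to\infty$$
as $g$ leaves every finite set. Yu \cite{Yu} proved the coarse Baum--Connes conjecture for finitely generated groups that embed coarsely into Hilbert space. These include amenable groups, hyperbolic groups, linear groups \cite{GHW}, mapping class groups \cite{Ham}, $\mathrm{Out}(F_n)$ \cite{BGH}, and Thompson's groups $F$, $T$ and $V$ \cite{Far}.

Groups with no such embedding were first constructed by Gromov \cite{Gro}. Further examples are due to Osajda \cite{Osa} and to Arzhantseva and Tessera \cite{AT2}. These groups were designed as counterexamples, starting from small cancellation theory over an infinite sequence of graphs.

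The \textbf{Brin--Thompson groups} $nV$ \cite{Brin} are the higher-dimensional versions of $V=1V$. They are simple and finitely presented, and even of type $F_\infty$ \cite{FMWZ}.

\begin{qst}\label{Q}
Let $n\ge 2$. Does $nV$ embed coarsely into Hilbert space? Is it exact?
\end{qst}

The closest earlier results concern actions. Callard and Salo \cite{CS} found distorted elements in $2V$, so $2V$ cannot act properly on a CAT(0) cube complex. More recently, $nV$ was shown to have property (T) for all sufficiently large $n$ \cite{FSS}. Neither property obstructs a coarse embedding, as the example of $SL_3(\mathbb Z)$ shows. \textbf{We answer both parts of Question \ref{Q} negatively, for every $n\geq 2$.}

\begin{theo}[$2V$ does not fit in any $L_p$]\label{Main}
Let $n\ge2$ and $1\le p<\infty$. Then $nV$ admits no coarse embedding into $L_p$.
\end{theo}

The range of $n$ is optimal by Farley's theorem on $V$ \cite{Far}.

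\begin{coro}[Non-exactness]
For $n\geq 2$ the group $nV$ does not have property A, has no amenable action on a compact space, and has a non-exact reduced $C^*$-algebra. It has no metrically proper affine isometric action on $L_p$ for $1\le p<\infty$.
\end{coro}

Indeed, property A, amenability of some action on a compact space, and exactness are equivalent \cite{HR,GK,Oza}, and they imply coarse embeddability into Hilbert space \cite{Yu}. If an action is proper, then $x\mapsto x^{-1}\cdot 0$ is a coarse embedding.

\subsection{Background}
Let $\Can=\{0,1\}^{\mathbb N}$. A \textbf{rectangle} is a set $u\Can\times v\Can$, where $u,v$ are finite binary strings. The group $2V$ consists of the bijections of $\Can^2$ that act by a prefix replacement $(uy,vy')\mapsto(u'y,v'y')$ on each piece of some finite partition into rectangles. It is finitely generated and simple \cite{Brin}. The group $nV$ is defined in the same way on $\Can^n$, and contains $2V$ when $n\ge2$.

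Coarse embeddings restrict to subgroups, and $L_p$ embeds coarsely into $L_2$ for $1\le p\le2$ \cite{Sch}. So it suffices to treat $2V$ and a fixed exponent $2\le p<\infty$. Besides the Riesz--Thorin theorem, the only analytic input is \textbf{Burkholder's inequality} \cite{Bur}: for every finite martingale difference sequence $(v_i)$ and all signs $\epsilon_i$,
\begin{equation}\label{Burk}
\Big\|\sum_i\epsilon_iv_i\Big\|_p\le(p-1)\Big\|\sum_iv_i\Big\|_p .
\end{equation}
By Fubini's theorem it also holds for martingales with values in $L_p$.

\textbf{Notation:} An \emph{involution} is an element whose square is $1$. Implied constants may depend on $p$ and on the starting level $j_0$ below, but never on the levels $j$ and $k$.

\subsection{Outline of the proof and plan of the paper}
In Section \ref{SecTower} we define a \emph{tower} in a group $\Gamma$. At each level $j$ it provides a finite group $A_j$ and an involution $b_j$, given by a wreath recursion in terms of $A_{j+1}$ and $b_{j+1}$. Many coordinates of the recursion carry generators of $A_{j+1}$, but \textbf{only one marked coordinate carries $b_{j+1}$}. This lets us truncate the recursion at any depth and obtain a finite set $X\subset\Gamma$, at least a sixth of which stays in $X$ under the top involution $b$.

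Sections \ref{SecAverage} and \ref{SecObstruction} show that a tower obstructs coarse embeddings. We average a given map on $X$ over finite subgroups, one level at a time. A de Finetti-type estimate passes invariance from level $j$ to level $j+1$, with a summable error. The increments of the averaging form a martingale, which is controlled by the gradient along $b$ \textbf{with a constant independent of the depth}.

Sections \ref{SecPrograms} and \ref{SecFinish} construct a tower in $2V$. The difficulty is that the recursion is infinite, whereas an element of $2V$ reads only finitely many bits. We arrange for each generator at level $j$ to execute a single letter of a word at level $j+1$. That letter is computed by a Turing machine which is given its own code. Section \ref{SecRemarks} discusses other target spaces.

Several ideas are borrowed. Obstructing embeddings by a Poincar\'e inequality relative to a subgroup is the idea behind the relative expanders of Arzhantseva and Tessera \cite{AT1}. Rozenman, Shalev and Wigderson \cite{RSW} propagate expansion through iterated wreath products, and our use of bounded generation follows Shalom \cite{Sha}. Turing machines were realized in $2V$ by Belk and Bleak \cite{BB}, and Callard and Salo \cite{CS} use reversible gates and Barrington's commutator trick \cite{Bar} to find short words there. The self-simulation is modelled on G\'acs \cite{Gac} and on Durand, Romashchenko and Shen \cite{DRS}.

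\section{\textbf{Towers of involutions}}\label{SecTower}

Let $\Gamma$ be a countable group. For $j\ge10$ put
$$d=j^3,\qquad \ell=2^{j^2},\qquad R_j=\F_2^{2j^2},\qquad \Omega_j=\{1,\dots,\ell\}\times R_j\times\F_2^{d}.$$
We call $(m,r,x)\in\Omega_j$ a \textbf{slot}, with \textbf{sheet} $m$, \textbf{row} $r$ and \textbf{column} $x$. The \textbf{marked slot} is $o=(5,0,0)$. Let $W_j=\Gamma^{\Omega_j}\rtimes\Sym(\Omega_j)$, with product
$$(g_\omega)\pi\cdot(h_\omega)\pi'=(g_\omega h_{\pi^{-1}\omega})\pi\pi'.$$
The $g_\omega$ are the \textbf{sections} of $(g_\omega)\pi$. For $g\in\Gamma$ and $Z\subset\Omega_j$, let $g[Z]\in\Gamma^{\Omega_j}$ equal $g$ on $Z$ and $1$ elsewhere.

A \textbf{gate} on $\F_2^N$ is a map that adds either $1$ or another coordinate to one coordinate. Every invertible affine map is a product of $O(N^2)$ gates. For $N\geq3$, every gate is a commutator of two gates.

Given involutions $(s_r)_{r\in R_j}$ in $\Gamma$, consider the following involutions of $W_j$.
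\begin{itemize}
\item[(G0)] $\beta\cdot s_0[o]$. Here $\beta$ permutes the sheets by $(1\,2)(4\,5)$ on the slots with nonzero row, and fixes the other slots.
\item[(G1)] $\prod_{r\ne0}s_r[\{1\}\times\{r\}\times H_i]$ for $1\le i\le d$, where $H_i=\{x:x_1=\dots=x_i=0\}$.
\item[(G2)] For each gate on $\F_2^d$, each $a\le 2j^2$ and each $v\in\F_2$: apply the gate to the column of every slot in sheet $1$ whose row satisfies $r_a=v$.
\item[(G3)] The sheet transpositions $(2\,3)$ and $(3\,4)$, on the slots with nonzero row.
\item[(G4)] The sheet transpositions $(m\;\,m+1)$ for $5\le m<\ell$, on all rows.
\item[(G5)] Each gate on $R_j\times\F_2^d$, applied to sheet $\ell$.
\end{itemize}
This list has fewer than $|R_{j-1}|$ entries. Pad it with copies of the identity and enumerate it in the given order as $(g_{j,r})_{r\in R_{j-1}}$, so that $g_{j,0}$ is (G0).

\begin{defi}[Tower]
Let $\langle z\rangle$ be a group of order $2$. A \textbf{tower} in $\Gamma$ consists of an integer $j_0\ge10$ and, for each $j\geq j_0$, involutions $(s_{j,r})_{r\in R_{j-1}}$ in $\Gamma$ and an injective homomorphism $\theta_j:W_j\times\langle z\rangle\to\Gamma$, such that
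$$s_{j,r}=\theta_j(g_{j,r}\,z)\qquad\text{for all } r\in R_{j-1},$$
where the $g_{j,r}$ are formed from the involutions $(s_{j+1,r})_{r\in R_j}$.
\end{defi}

Theorem \ref{Main} follows from the next two propositions.

\begin{prop}[Towers obstruct embeddings]\label{PropObstruct}
A countable group with a tower has no coarse embedding into $L_p$, for $2\le p<\infty$.
\end{prop}

\begin{prop}[Existence]\label{PropExist}
The group $2V$ has a tower.
\end{prop}

Fix a tower until the end of Section \ref{SecObstruction}. When working at level $j$, we identify $W_j\times\langle z\rangle$ with its image in $\Gamma$ and write $s_r=s_{j+1,r}$. Put
$$b_j=s_{j,0},\qquad A_j=\langle s_{j,r}:r\neq0\rangle .$$
For $m\le5$, let $E^m_j$ be the abelian group of all products $\prod_{r\ne0}s_r[\{m\}\times\{r\}\times Z_r]$ in which every $|Z_r|$ is even. Let $Q_j$ be the affine group of $R_j\times\F_2^d$, acting on sheet $5$. It is $2$-transitive there. Let $\Alt(5)$ permute the first five sheets on the slots with nonzero row, and let $\tau=(2\,3\,4)$. Define
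$$D_j=E_j^1\times\langle\tau\rangle,\qquad N_j=D_j\times Q_j,\qquad B_j=(E_j^1\times\dots\times E_j^5)\rtimes\Alt(5).$$
Note that $B_j$ commutes with $g[o]$ for every $g\in\Gamma$.

\begin{lemm}[Finite subgroups]\label{LemFinite}
The group $A_j$ is finite, and there is a finite subgroup $K_j\ni b_j$ with $|A_jK_j|\le6|K_j|$.
\end{lemm}
\begin{proof}
Every element of $A_j$ preserves each set $\{1\}\times\{r\}\times\F_2^d$, has sections in $\langle s_r\rangle$ on it, and has trivial sections outside sheet $1$. Hence $A_j$ is finite, for every $j$.

Let $A^\circ$ be generated by $z$, (G1), (G2), (G4) and (G5), and let $\Sigma\cong\Sym(3)$ be generated by (G3). These two groups commute, and $A_j=\Sigma A^\circ$. The group $K_j=\langle A^\circ,b_j\rangle$ preserves the union of sheets $1$ and $2$. Its sections lie in $A_{j+1}$ on these sheets, and in $\langle b_{j+1}\rangle$ elsewhere. So $K_j$ is finite, and $A_jK_j=\Sigma K_j$.
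\end{proof}

\begin{lemm}[Bounded generation]\label{LemBounded}
The element $b_j$ normalizes $B_j$. There is an absolute constant $C_0$ such that every element of $B_j$ is a product of $C_0$ elements of $D_j\cup b_jD_jb_j$. Every element of $B_j$ is also a product of three involutions of $B_j$.
\end{lemm}
\begin{proof}
Conjugation by $b_j$ acts on $B_j$ as conjugation by $\beta\in\Alt(5)$. The cycles $\tau$ and $\beta\tau\beta=(1\,3\,5)$ generate $\Alt(5)$, and each $E^m_j$ is an $\Alt(5)$-conjugate of $E^1_j$. This proves the first two claims. For the third, the product of the $E_j^m$ has exponent $2$, and every element of $\Alt(5)$ is a product of two involutions of $\Alt(5)$.
\end{proof}

Call a word in the letters $(s_{j,r})_{r\neq0}$ \textbf{balanced} if each letter occurs an even number of times. The factors $z$ cancel in such a word. Let $T_j\subset N_j$ consist of $Q_j$, of $\langle\tau\rangle$, and of the elements
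\begin{equation}\label{Tests}
s_r[\{1\}\times\{r\}\times(H\triangle H')],
\end{equation}
where $r\ne0$ and $H,H'\subset\F_2^d$ are affine subspaces of the same positive codimension. Taking $H$ and $H'$ to be points shows that every element of $N_j$ is a product of $2^{O(j^3)}$ elements of $T_j$.

\begin{lemm}[Balanced words]\label{LemBalanced}
Every element of $T_j$ is represented by a balanced word of length $2^{O(j^2)}$. In particular $N_j\subset A_j$.
\end{lemm}
\begin{proof}
The elements $\tau^{\pm1}$ are commutators of the generators (G3). An element of $Q_j$ is a product of $O(d^2)$ commutators of generators (G5), conjugated by a word of length less than $\ell$ in (G4). These words are balanced.

If one gate is applied on a set of rows $U$ and another on a set of rows $U'$, then their commutator acts only on $U\cap U'$. Taking $2j^2-1$ successive commutators of generators (G2), we can thus apply any gate to a single row $r$ of sheet $1$, by a word of length $2^{O(j^2)}$. The same then holds for any invertible affine map. Let $H,H'$ have codimension $i$, and choose such words $u,u'$ carrying $H_i$ to $H,H'$. If $a$ is the generator (G1) with index $i$, then $uau^{-1}u'au'^{-1}$ is a balanced word for \eqref{Tests}.
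\end{proof}

For $r\neq 0$, put $o_r=(5,r,0)$ and $t_r=s_r[\{o,o_r\}]\in W_j$. Since the slots $o_r$ are distinct, we have the following.

\begin{obs}[Reaching the marked slot]\label{ObsSubst}
If a balanced word in the $s_{j+1,r}$ represents $w$, then the same word in the $t_r$ represents $w[o]$.
\end{obs}

Define injective endomorphisms of $\Gamma$ by $\Phi_{j_0}=\mathrm{id}$ and $\Phi_{j+1}(g)=\Phi_j(\theta_j(g[o]))$. Write $b=b_{j_0}$. Since $b_j\,g[o]\,b_j=(b_{j+1}gb_{j+1})[o]$, induction gives
\begin{equation}\label{Conj}
b\,\Phi_j(g)\,b=\Phi_j(b_jgb_j)\qquad\text{for all } g\in\Gamma .
\end{equation}

\begin{lemm}[A crude length bound]\label{LemLength}
Every element of $\Phi_j(N_j)\cup\Phi_j(B_j)$ is a product of $2^{O(j^4)}$ elements of $N_{j_0}\cup\{b\}$.
\end{lemm}
\begin{proof}
Suppose that $\lambda_j\geq1$ factors suffice for $\Phi_j(N_j)$. By Lemma \ref{LemBounded} and \eqref{Conj}, $O(\lambda_j)$ factors suffice for $\Phi_j(B_j)$. The same holds for $\Phi_j(t_r)$, because $t_r$ is a $Q_j$-conjugate of an element of $E^5_j$. Lemma \ref{LemBalanced} and Observation \ref{ObsSubst} now allow $\lambda_{j+1}=2^{O(j^3)}\lambda_j$.
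\end{proof}

\section{\textbf{Passing invariance to the next level}}\label{SecAverage}

Let a group act on a finite set $X$, equipped with the uniform probability measure. For $F:X\to L_p$ write
$$\|F\|=\big(\e_x\|F(x)\|_p^p\big)^{1/p},\qquad (gF)(x)=F(g^{-1}x),\qquad P_HF=\frac1{|H|}\sum_{h\in H}hF,$$
where $H$ is a finite subgroup. Let $U$ be a real linear combination of group elements whose coefficients have absolute sum at most $2$, and let $\|U\|_2$ be its norm on scalar $L_2(X)$. Interpolation between $L_2(X)$ and $L_\infty(X)$, followed by Fubini's theorem, gives
\begin{equation}\label{Interp}
\|UF\|\le2\|U\|_2^{2/p}\|F\|.
\end{equation}

\begin{lemm}[Testing invariance on $T_j$]\label{LemGap}
If $N_j$ acts on $X$, then for every $F$,
$$\|F-P_{N_j}F\|\le2^{O(j^2)}\max_{t\in T_j}\|tF-F\|.$$
\end{lemm}
\begin{proof}
The group $N_j$ is the direct product of $Q_j$, $\langle\tau\rangle$ and one factor for each nonzero row. By the triangle inequality it suffices to treat each factor, and the first two are contained in $T_j$. A row factor $E$ is the group of even subsets of $\F_2^d$. Its nontrivial characters have the form $Z'\mapsto(-1)^{|Z\cap Z'|}$ with $1\le|Z|\le2^{d-1}$.

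We use the isolation argument of Valiant and Vazirani \cite{VV}. Given $Z$, choose $1\le i\le d$ with $\mu=2^{-i}|Z|\in(1/4,1/2]$. A uniformly random affine subspace $H$ of codimension $i$ contains a given point with probability $2^{-i}$, and two given points with probability at most $4^{-i}$. So $|Z\cap H|=1$ with probability at least $\mu-\mu^2\ge3/16$, and $Z\cap H=\emptyset$ with probability at least $1/2$. For an independent copy $H'$, the number $|Z\cap(H\triangle H')|$ is therefore odd with probability at least $3/16$.

Now choose $i$ uniformly, then $H$ and $H'$, and let $t$ be the element \eqref{Tests}. The operator $M=\e(1+t)/2$ acts on each nontrivial character by a scalar in $[0,1-3/(16d)]$. By \eqref{Interp}, $M^m-P_E$ has norm at most $1/2$ for some $m=O(d)$. Applying it to $F-P_EF$ gives
$$\|F-P_EF\|\le2\|F-M^mF\|\le m\max_{t\in T_j}\|tF-F\|.\qedhere$$
\end{proof}

The next lemma says that averaging over the unmarked rows of sheet $5$ creates invariance at the marked slot.

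\begin{lemm}[The marked slot imitates the others]\label{LemTransfer}
Let $A_{j+1}^{\Omega_j}\rtimes\Sym(\Omega_j)$ act on $X$, and put $\Pi'=P_{E^5_j}$. If $F$ is $Q_j$-invariant, then
$$\big\|(1-P_{N_{j+1}[o]})\Pi'F\big\|\le2^{O(j^2)}\,2^{-j^3/(2p)}\,\|F-\Pi'F\|.$$
\end{lemm}
\begin{proof}
By Lemmas \ref{LemBalanced} and \ref{LemGap} at level $j+1$, and by Observation \ref{ObsSubst}, it suffices to prove the same bound for $\|(t_r-1)\Pi'F\|$ with $r\neq0$ fixed. For a slot $\omega$ in sheet $5$ write $S_\omega=s_r[\omega]$, so that $t_r=S_oS_{o_r}$.

\textbf{STEP 1: The operator $U=(t_r-1)\Pi'P_{Q_j}$ satisfies $\|U\|_2\le2\cdot2^{-d/4}$.}
Let $\varphi\in L_2(X)$ be a real $Q_j$-invariant unit vector, and put $y=\Pi'\varphi$. Let $\bar S_0$ and $\bar S_r$ be the averages of $S_\omega$ over rows $0$ and $r$ of sheet $5$. By $2$-transitivity, $\langle S_\omega\varphi,S_{\omega'}\varphi\rangle$ has the same value $\alpha\geq-1$ for all $\omega\neq\omega'$. Hence
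$$\|(\bar S_0-\bar S_r)\varphi\|_2^2=2(1-\alpha)2^{-d}\le4\cdot2^{-d}.$$
Both averages commute with $\Pi'$, so $\|(\bar S_0-\bar S_r)y\|_2\le2\cdot2^{-d/2}$.

Since $y$ is $E^5_j$-invariant, $S_{o_r}y=\bar S_ry$. The column translations in $Q_j$ normalize $E_j^5$, so they fix $y$ and $\bar S_ry$. Averaging over them gives $\langle S_oy,\bar S_ry\rangle=\langle\bar S_0y,\bar S_ry\rangle$. Therefore
$$\|t_ry-y\|_2^2=\|S_oy-\bar S_ry\|_2^2=2\langle(\bar S_r-\bar S_0)y,\bar S_ry\rangle\le4\cdot2^{-d/2}.$$

\textbf{STEP 2: Removing the invariant part.}
Let $\tilde E$ be the group of all $s_r[Z]$ with $Z$ an even subset of sheet $5$. It contains $t_r$ and is normalized by $Q_j$. As $t_r$ commutes with $\Pi'$,
$$(t_r-1)\Pi'F=U(F-P_{\tilde E}F).$$
An even subset of sheet $5$ is a disjoint union of at most $|R_j|$ even subsets of single rows and at most $|R_j|$ pairs. So every element of $\tilde E$ is a product of at most $2|R_j|$ $Q_j$-conjugates of elements of $E_j^5$. Each such conjugate moves $F$ by at most $2\|F-\Pi'F\|$. Thus $\|F-P_{\tilde E}F\|\le4|R_j|\,\|F-\Pi'F\|$. Step 1 and \eqref{Interp} finish the proof.
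\end{proof}

\section{\textbf{The obstruction: a martingale along the tower}}\label{SecObstruction}

We prove Proposition \ref{PropObstruct}. Suppose that $f:\Gamma\to L_p$ is a coarse embedding. Rescale it so that
$$\|f(gx)-f(x)\|_p\le1\qquad\text{for all } x\in\Gamma,\ g\in N_{j_0}\cup\{b\}.$$
Fix a depth $k>j_0$.

\textbf{STEP 1: Truncating the tower.}
Define finite subsets of $\Gamma$ by $X_k=A_kK_k$ and, for $j_0\le j<k$,
$$X_j=\big\{\theta_j\big((x_\omega)\pi z^\epsilon\big):\ x_\omega\in X_{j+1},\ \pi\in\Sym(\Omega_j),\ \epsilon\in\{0,1\}\big\}.$$
If every section of an element of $W_j\times\langle z\rangle$ preserves $X_{j+1}$ under left multiplication, then that element preserves $X_j$. By downward induction $A_jX_j=X_j$. It follows that for $j<k$ the group $A_{j+1}^{\Omega_j}\rtimes\Sym(\Omega_j)$ acts on $X:=X_{j_0}$ through $\Phi_j$.

Taking the section at $o$ defines maps $X_j\to X_{j+1}$, which carry uniform measure to uniform measure. The composite $X\to X_j$ intertwines $\Phi_j(g)$ with $g$ whenever $gX_j=X_j$. Call a point of $X_j$ \textbf{open} if its image in $X_k$ lies in $K_k$, and let $J$ be the indicator function of the open points of $X$. Then, for $j<k$:
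\begin{itemize}
\item[(i)] $b$ permutes the open points of $X$. Indeed $b_kK_k=K_k$, and $b_j$ multiplies the section at $o$ by $b_{j+1}$ while permuting the other sections.
\item[(ii)] $J$ is $\Phi_j(B_j)$-invariant, since $B_j$ does not change the section at $o$.
\item[(iii)] The $2^{j^3}$ translates of $J$ by the column translations in $\Phi_j(Q_j)$ are independent, since they depend on different sections. Each has mean $|K_k|/|X_k|\ge1/6$.
\end{itemize}

From now on we drop $\Phi_j$ from the notation for subgroups. Thus $B_j$ commutes with $B_{j'}$ and $N_{j'}$ for $j'>j$. Put $\Pi_j=P_{B_j}$ and $\Pi_j'=P_{E^5_j}$. Define $\nabla F(x)=F(bx)-F(x)$ at open points, and $\nabla F(x)=0$ elsewhere. Then $\|\nabla F\|\le2\|F\|$. By \eqref{Conj} and Lemma \ref{LemBounded}, $b$ normalizes $B_j$, so $\nabla$ commutes with every $\Pi_j$.

Starting from $F_{j_0}=P_{N_{j_0}}(f|_X)$, define for $j_0\le j<k$
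$$F_{j+1}=P_{N_{j+1}}\Pi_jF_j,\qquad G_j=F_j-\Pi_jF_j,\qquad \Delta_j=\Pi_jF_j-F_{j+1}.$$
The function $F_j$ is invariant under $N_j$ and under $B_i$ for $i<j$. Moreover
\begin{equation}\label{Telescope}
F_{j_0}-F_k=\sum_jG_j+\sum_j\Delta_j .
\end{equation}

\textbf{STEP 2: Recovering an increment from its gradient.}
Put $u_j=JG_j$ and $v_j=\nabla G_j$. By (i), $b$ acts on functions supported on the open points, and $v_j=bu_j-u_j$. The function $u_j$ is invariant under $D_j\subset N_j\cap B_j$, and $\Pi_ju_j=0$. An element $g\in b D_jb$ fixes $bu_j$, so
$$(g-1)u_j=(1-g)v_j.$$
Write any $g\in B_j$ as a product of $C_0$ factors as in Lemma \ref{LemBounded}, and telescope. This expresses $u_j-gu_j$ as a sum of $C_0$ terms $(h-h')v_j$ with $h,h'\in B_j$. Averaging over $g$, we obtain a random pair $(h_j,h_j')$ of elements of $B_j$ such that
\begin{equation}\label{Recover}
u_j=C_0\,\e\,[h_jv_j-h_j'v_j].
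\end{equation}

\textbf{STEP 3: The errors are summable.}
Let $a_j=\|\nabla F_j\|$, so that $a_{j_0}\le3$ and $\|v_j\|\le2a_j$. Put $Y=F_j-\Pi_j'F_j$. Then $JY=(1-\Pi'_j)u_j$, and \eqref{Recover} gives $\|JY\|\le8C_0a_j$.

The function $Y$ is invariant under the column translations in $Q_j$. So the same bound holds with $J$ replaced by any of the translates in (iii). Take $j^5$ of them. Their supports cover $X$ up to a set of measure at most $(5/6)^{j^5}$. By Lemma \ref{LemLength}, both $F_j$ and $\Pi_j'F_j$ are pointwise within $2^{O(j^4)}$ of $f$. Hence
$$\|Y\|\le8C_0j^5a_j+2^{O(j^4)}(5/6)^{j^5/p}=O\big(j^5(1+a_j)\big).$$
Since $\Delta_j=\Pi_j(1-P_{N_{j+1}})\Pi'_jF_j$, Lemma \ref{LemTransfer} yields
$$\|\Delta_j\|\le\varepsilon_j(1+a_j),\qquad \varepsilon_j=2^{O(j^2)}2^{-j^3/(2p)}.$$
Also $a_{j+1}\le\|\Pi_j\nabla F_j\|+2\|\Delta_j\|$, so $1+a_{j+1}\le(1+2\varepsilon_j)(1+a_j)$. As $\sum_j\varepsilon_j<\infty$, we get, uniformly in $k$,
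$$\max_{j\le k}a_j=O(1),\qquad \sum_j\|\Delta_j\|=O(1).$$
Applying $\nabla$ to \eqref{Telescope} now shows that $\|\sum_jv_j\|=O(1)$.

\textbf{STEP 4: Summing over all levels at once.}
Each $v_j$ is invariant under $B_i$ for $i<j$, and satisfies $\Pi_jv_j=0$. Given involutions $h_j\in B_j$, consider the chain of finite groups
$$1\le\langle h_{j_0}\rangle\le B_{j_0}\le B_{j_0}\langle h_{j_0+1}\rangle\le B_{j_0}B_{j_0+1}\le\dots\le B_{j_0}\cdots B_{k-1}.$$
Their averaging operators are conditional expectations onto decreasing $\sigma$-algebras. The corresponding martingale differences of $\sum_jv_j$ are the functions $\frac12(1-h_j)v_j$ and $\frac12(1+h_j)v_j$. Changing the signs of the former, \eqref{Burk} gives
$$\Big\|\sum_jh_jv_j\Big\|\le(p-1)\Big\|\sum_jv_j\Big\|.$$
The sequence $(h_jv_j)$ again has the two properties of $(v_j)$ that we used. So by Lemma \ref{LemBounded} the inequality holds for arbitrary $h_j\in B_j$, with constant $(p-1)^3$. From \eqref{Recover} we conclude that
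$$\Big\|\sum_ju_j\Big\|\le2C_0(p-1)^3\Big\|\sum_jv_j\Big\|=O(1).$$

\textbf{STEP 5: The contradiction.}
Multiply \eqref{Telescope} by $J$ and use $\|f-F_{j_0}\|\le1$. This gives $\|J(f-F_k)\|=O(1)$. Choose $g_k\in B_{k-1}\setminus\{1\}$. It fixes both $J$ and $F_k$, so $\|J(g_k^{-1}f-f)\|=O(1)$. Since $J$ has mean at least $1/6$,
$$\inf_{x\in\Gamma}\|f(g_kx)-f(x)\|_p=O(1)\qquad\text{uniformly in }k.$$
The subgroup $\Phi_k(\Gamma)$ contains $g_{k'}$ for every $k'>k$, but does not contain $g_k$. Hence the $g_k$ are pairwise distinct, and $f$ is not a coarse embedding. \qed

\section{\textbf{Running programs by short words}}\label{SecPrograms}

View a point $(y,y')\in\Can^2$ as the tape $\dots y_2y_1y_1'y_2'\dots$. The shift $\sigma\in2V$ moves the first bit of $y'$ to the front of $y$. Let $V_L$ and $V_R$ be the copies of $V$ acting on $y$ and on $y'$. From now on $z\in V_R$ is the flip of $y_1'$.

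Being simple and finitely generated, $2V$ has a finite generating set $S$ consisting of involutions. Fix one with $z\in S$.

\begin{obs}\label{ObsGen}
The group $2V$ is generated by $V_L$, $V_R$ and $\sigma$.
\end{obs}
\begin{proof}
An involution $g$ defined on a partition $\mathcal P$ permutes the common refinement of $\mathcal P$ and $g\mathcal P$ by prefix replacements. After subdividing, $g$ is thus a product of transpositions of disjoint rectangles $R=u\Can\times v\Can$ and $R'=u'\Can\times v'\Can$ with $|u|,|u'|\ge2$. Choose $R''=u''\Can\times v'\Can$ disjoint from both, with $|u''|=|u|$. Powers of $\sigma$ conjugate $(R\,R'')$ into $V_R$ and $(R''\,R')$ into $V_L$. Finally $(R\,R')=(R\,R'')(R''\,R')(R\,R'')$.
\end{proof}

A \textbf{straight-line program} describes a word by a list of definitions. Each entry is the empty word, a letter of $S$, or the concatenation of two earlier entries. The length of the word, and its letter at a given position, can be computed in time polynomial in the size of the program. Taking an $m$-th power adds $O(\log m)$ entries.

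The elements below depend on an integer $j$, on the code $e$ of a one-tape Turing machine, and on further data of size $O_e(j^{O(1)})$. Here $O_e$ allows a constant factor depending on $e$. Call such a family of elements \textbf{short} if a single algorithm, given these parameters, outputs in time $O_e(j^{O(1)})$ a straight-line program for a representing word of length $O_e(2^{O(j)})$.

Shortness is preserved by inverses, by products of $O_e(j^{O(1)})$ members of a short family, and by powers with exponent $O_e(2^{O(j)})$. We record three consequences. All tape positions in them are within $O_e(2^{O(j)})$ of the origin.
\begin{itemize}
\item[(S1)] If $g$ is short, so is the ordered product of its translates along an arithmetic progression, because $\prod_{i=0}^{m-1}\sigma^{wi}g\sigma^{-wi}=(g\sigma^w)^m\sigma^{-wm}$. Taking for $g$ a swap of adjacent bits, we see that cyclic rotations of intervals are short. Hence so are swaps of any two bits.
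\item[(S2)] An invertible operation on $O_e(1)$ specified bits is short. Indeed, swaps bring these bits next to the origin, and a word for the operation there can be found by exhaustive search in time $O_e(1)$.
\item[(S3)] For $g\in2V$, let $\kappa_N(g)$ act on $(y,\xi y')$, where $|\xi|=N$, by applying $g$ to $(y,y')$ and keeping $\xi$. For fixed $g$ and $N=j^{O(1)}$ this element is short. As $\kappa_N$ is a homomorphism, it suffices to check the generators in Observation \ref{ObsGen}. The map $\kappa_N$ fixes $V_L$ and conjugates $V_R$ by $\sigma^N$. It sends $\sigma$ to the product of $\sigma$ and a rotation of $N+1$ bits.
\end{itemize}

By convention, a machine accepts by halting in an accepting state on its starting cell. Fix $N=j^{O(1)}$ and a string $u$ of length $O_e(j^{O(1)})$. For $\xi\in\{0,1\}^N$, put $\phi(\xi)=1$ if machine $e$ accepts $u\xi$ within $2^j$ steps, and $\phi(\xi)=0$ otherwise. Write points as $(y,\xi\eta y')$, where $\eta$ is one bit.

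\begin{lemm}[Evaluating a program]\label{LemEval}
The element $\chi\in 2V$ that adds $\phi(\xi)$ to $\eta$ modulo $2$, and changes nothing else, is short.
\end{lemm}
\begin{proof}
Let $m=2^j$. Encode a machine cell, including the state if the head is there, by $w=O_e(1)$ bits, with the blank encoded by zeros. Consider a table of $m+1$ configurations, each of width $q=2m+|u|+N+4$, with the input centred. Lay out its cells $c_1,\dots,c_{(m+1)q}$ consecutively in the first $M=w(m+1)q$ bits of $y$.

Let $\Lambda\in2V$ first add the initial configuration, bitwise modulo $2$, to the first line of the table. Then, for $i=2,\dots,mq-1$ in turn, let it add $\delta(c_{i-1},c_i,c_{i+1})$ to $c_{i+q}$. Here $\delta$ is the local rule of the machine, extended by zero to invalid triples. By (S1) and (S2), $\Lambda$ is short. If $y$ begins with $0^M$, then $\Lambda$ writes down the true computation, since the margins stay blank.

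We now compute, copy and uncompute, as in Bennett \cite{Ben}. Apply $\Lambda$, add $y_{M+1}$ to $\eta$ if the starting cell of the last line shows acceptance, and apply $\Lambda^{-1}$. The resulting short element $\Theta$ adds $y_{M+1}\psi(y_1\dots y_M,\xi)$ to $\eta$, for some function $\psi$ with $\psi(0^M,\xi)=\phi(\xi)$.

It remains to remove the dependence on $y$. Fix $t\in V_L$ with $t(0y)=00y$ for all $y$, and let $\nu_1$ flip $y_2$ when $y_1=0$. Then $\nu=t^{M-1}\nu_1t^{1-M}$ flips $y_{M+1}$ exactly when $y$ begins with $0^M$. So $(\Theta\nu)^2$ adds $\phi(\xi)$ to $\eta$ when $y$ begins with $0^M$, and is the identity elsewhere. Its conjugate $t^{1-M}(\Theta\nu)^2t^{M-1}$ does the same with the condition $y_1=0$. The product of this element and its conjugate by the flip of $y_1$ is $\chi$.
\end{proof}

We need two kinds of \textbf{controlled operation}, performed when $\phi(\xi)=1$:
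\begin{itemize}
\item applying a letter $s\in S$ to $(y,y')$;
\item flipping a specified bit of $\xi$ on which $\phi$ does not depend.
\end{itemize}
Let $\alpha$ be the same operation performed instead when $\eta=1$. It is short by (S3) or (S2). Since the operation is an involution, the controlled operation equals
\begin{equation}\label{Control}
(\alpha\chi)^2 .
\end{equation}
The short word \eqref{Control} is defined for every $e$, and \textbf{writing down its straight-line program does not involve running machine $e$}.

\section{\textbf{Closing the recursion: proof of Theorem \ref{Main}}}\label{SecFinish}

It remains to prove Proposition \ref{PropExist}. Let $\Gamma=2V$.

\textbf{STEP 1: Standard copies of the wreath products.}
Identify $\Omega_j$ with the binary strings of length $3j^2+j^3$. Number the sheets by the reflected Gray code, so that consecutive sheets differ in one bit. Write points of $\Can^2$ as $(y,\zeta\omega\eta y')$, where $\omega\in\Omega_j$ and $\zeta,\eta$ are bits. Define an injective homomorphism $\rho_j:W_j\times\langle z\rangle\to2V$ as follows: $(g_\omega)$ applies $g_\omega$ to $(y,y')$, permutations act on $\omega$, and $z$ flips $\zeta$.

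For $g\in W_j$, let $g^\sharp\in2V$ act as $\rho_j(g)$ when $\zeta=1$, and as the identity when $\zeta=0$. If $g$ is an involution, then
\begin{equation}\label{Sharp}
g^\sharp z(g^\sharp)^{-1}=\rho_j(gz).
\end{equation}

\textbf{STEP 2: The words.}
The permutation $\pi_{j,r}$ underlying the $r$-th entry of the list (G0)--(G5) depends only on $j$ and $r$. It is a product of at most two operations of the form ``flip a specified bit of $\omega$ if a condition on the other bits holds''. These bits and conditions can be computed in time polynomial in $j$.

Suppose that $g\in W_j$ has underlying permutation $\pi_{j,r}$ and has all its sections in $S\cup\{1\}$. Then $g^\sharp$ is obtained by performing these flips, and then one controlled application of each letter of $S$. All the controlling conditions are functions of $\xi=\zeta\omega$, and only these conditions depend on the sections of $g$.

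For an arbitrary code $e$ and $r\in R_{j-1}$, let $c(e,j,r)$ be the product of the words \eqref{Control} for this sequence of operations, with the $i$-th operation controlled by machine $e$ on the string $u=(e,1^j,r,i)$. By Section \ref{SecPrograms}, $c(e,j,r)$ has length $O_e(2^{O(j)})$, and any one of its letters can be computed in time $O_e(j^{O(1)})$.

\textbf{STEP 3: What the words should represent.}
For $r\in R_j$, truncate $c(e,j+1,r)$, or pad it with $1$'s, to exactly $\ell-5$ letters $\gamma_{r,1},\dots,\gamma_{r,\ell-5}$. Define involutions $(\hat g_{j,r})_{r\in R_{j-1}}$ of $W_j$, depending on $e$, by modifying the list (G0)--(G5):
\begin{itemize}
\item in (G0) and (G1), replace every $s_r$ by the letter $z\in S$;
\item in (G4), give the transposition $(m\;\,m+1)$ the section $\gamma_{r,\ell-m}$ at all slots $(m,r,x)$ and $(m+1,r,x)$;
\item leave the other entries unchanged.
\end{itemize}
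All their sections lie in $S\cup\{1\}$.

Let $\mathcal M$ be a Turing machine which, on input $(e,1^j,r,i)\xi$, decides the $i$-th controlling condition of $\hat g_{j,r}^{\,\sharp}$ at $\xi$. It needs at most one letter of one word $c(e,j+1,\cdot)$, so it can be chosen to run in time $O_e(j^{O(1)})$.

\textbf{Now let $e$ be the code of $\mathcal M$ itself.} Choose $j_0\geq10$ so that two things hold for all $j\ge j_0$. First, $\mathcal M$ halts on the above inputs within $2^j$ steps. Second, every $c(e,j+1,r)$ has length at most $2^{j^2}-5$, so no truncation occurs. Then the element $c_{j,r}\in2V$ represented by $c(e,j,r)$ satisfies
\begin{equation}\label{Fixed}
c_{j,r}=\hat g_{j,r}^{\,\sharp}\qquad\text{for all } j\ge j_0 .
\end{equation}

\textbf{STEP 4: Changing coordinates in each slot.}
Define involutions $s_{j,r}=c_{j,r}\,z\,c_{j,r}^{-1}$, and form the $g_{j,r}$ from $(s_{j+1,r})_{r\in R_j}$ as in Section \ref{SecTower}. Let $C\in\Gamma^{\Omega_j}$ have section
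$$\gamma_{r,1}\gamma_{r,2}\cdots\gamma_{r,\,\ell-\max(m,5)}$$
at the slot $(m,r,x)$. This section equals $c_{j+1,r}$ on the first five sheets, and $1$ on sheet $\ell$. We claim that
$$C^{-1}g_{j,r}C=\hat g_{j,r}\qquad\text{for all } r\in R_{j-1}.$$
Indeed, $\beta$ and the permutations (G2), (G3), (G5) commute with $C$. In (G0) and (G1), each section $s_{j+1,r}$ sits in row $r$ of sheet $1$ or $5$, so it is conjugated to $z$. For a transposition $\pi$ in (G4), $C^{-1}\pi C=(C_\omega^{-1}C_{\pi\omega})\pi$. On sheets $m$ and $m+1$ these sections are $\gamma_{r,\ell-m}^{\pm1}=\gamma_{r,\ell-m}$.

Finally, put $\theta_j(gz^\epsilon)=\rho_j(C^{-1}gC\,z^\epsilon)$. This is an injective homomorphism, and by \eqref{Sharp} and \eqref{Fixed},
$$\theta_j(g_{j,r}z)=\rho_j(\hat g_{j,r}z)=c_{j,r}\,z\,c_{j,r}^{-1}=s_{j,r}.$$
We have constructed a tower in $2V$. This proves Proposition \ref{PropExist}, and with it Theorem \ref{Main}. \qed

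\section{\textbf{Remarks on other targets}}\label{SecRemarks}

The target space entered the proof only through \eqref{Burk}, with some constant, and \eqref{Interp}, with some positive exponent. Both hold for the Schatten classes $S_p$ with $1<p<\infty$, by the UMD property and complex interpolation \cite{HNVW}. So $2V$ does not embed coarsely into these spaces either.

Our argument bounds the displacement of a map only along the subgroups $B_j$. It does not show that the sets $X$ are expanders, and it leaves the following open.

\begin{qst}
Does $2V$ coarsely contain a sequence of bounded degree expanders? Does it embed coarsely into some uniformly convex Banach space?
\end{qst}

\end{document}
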